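\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[a4paper,margin=3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathrm{P}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\ind}{\mathbf{1}}

\title{Continuation past blow-up for the stochastic heat equation with superlinear noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For $\gamma>3/2$, solutions of $\partial_tu=\partial_x^2u+u^\gamma\dot W$ can become infinite in finite time. We prove that there is nevertheless exactly one solution for all time, if mass is allowed to disappear on a small closed set. Every Lipschitz truncation of the equation converges to this solution, and the comparison principle survives. Almost surely on the event of blow-up, the blow-up set has parabolic Hausdorff dimension $(2\gamma-3)/(2\gamma-2)$.
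\end{abstract}

\section{Introduction}

This paper concerns the equation
\begin{equation}\label{eq:she}
\partial_tu_t(x)=\partial_x^2u_t(x)+u_t(x)^\gamma\,\dot W(t,x),\qquad t\ge0,\ x\in\R,
\end{equation}
where $\dot W$ is space-time white noise and $\gamma>3/2$. The initial profile $u_0$ is nonrandom, bounded, continuous and nonnegative.

If $u^\gamma$ is replaced by a Lipschitz function, there is a unique global solution \cite{Walsh}, and ordered initial profiles give ordered solutions \cite{MuellerSupport,Shiga}. Foondun, Joseph and Li \cite{FJL}, building on \cite{JKM}, obtained such comparison principles for colored noise by proving them for approximating systems and passing to the limit. That approach is our starting point. Their convergence estimates depend on the Lipschitz constant, and we ask what remains when the noise is strong enough to make the solution explode.

On a bounded spatial domain, Mueller \cite{MuellerLong} showed that there is no blow-up for $\gamma<3/2$, and Salins \cite{Salins} proved the same for $\gamma=3/2$. Blow-up has positive probability for large $\gamma$ by Mueller and Sowers \cite{MS}, and for all $\gamma>3/2$ by Mueller \cite{MuellerCritical}. More recent work treats colored noise, the whole space and superlinear drifts \cite{CFHS,JO,SZ1,SZ2}. These papers decide whether blow-up happens, and their solutions end when it does. For deterministic semilinear heat equations there is a theory of continuation by monotone approximation, and the continuation is often identically infinite \cite{BC,GV}. We know of no earlier result on continuing \eqref{eq:she}, or on the size of its blow-up set.

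We need some notation. Put
\[
D:=\frac{2\gamma-3}{2\gamma-2}\in(0,1),\qquad q:=4\gamma-3>2\gamma,\qquad \varrho_t(x):=\frac{e^{-t}}{\cosh(x/2)},
\]
and $\sL:=\partial_t-\partial_x^2$. We write $\cP^s$ and $\dim$ for Hausdorff measure and dimension in the parabolic metric $|t-t'|^{1/2}+|x-x'|$. Random fields are extended by zero to $t<0$. The filtration $(\cF_t)$ satisfies the usual conditions and may be larger than that of $W$. A random measure $\mu$ is called predictable if $t\mapsto\mu([0,t]\times A)$ is predictable for every bounded Borel set $A$.

\begin{definition}\label{def}
A solution of \eqref{eq:she} is a predictable field $u\ge0$ with $\E\iint\varrho\,u^{2\gamma}<\infty$, together with a predictable Radon measure $\mu\ge0$ on $[0,\infty)\times\R$, such that almost surely
\begin{itemize}
\item[(i)] $\sL u=\delta_0\otimes u_0+u^\gamma\dot W-\mu$ as distributions on $\R^2$;
\item[(ii)] there is a closed set $E$ with $\cP^1(E)=0$, outside of which $\mu$ vanishes and $u$ is locally bounded.
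\end{itemize}
\end{definition}

Thus \eqref{eq:she} holds away from a small set, and no mass is created on that set. Our main result is that this determines the solution for all time.

\begin{theorem}\label{thm:main}
Equation \eqref{eq:she} has a solution $(u,\mu)$ which is adapted to $W$. Any solution with the same noise and initial profile equals $u$ almost everywhere. Any solution with the same noise and a larger initial profile is at least $u$ almost everywhere.
\end{theorem}

Local solutions are normally built by modifying $u^\gamma$ above a level $n$, and the modified equations are discarded at the blow-up time. The next theorem says that they still converge afterwards, whatever the modification.

\begin{theorem}\label{thm:approx}
Let $\sigma_n$ be any Lipschitz functions with $\sigma_n(y)=y^\gamma$ for $0\le y\le n$. Let $v^n$ solve \eqref{eq:she} with $\sigma_n$ in place of $y^\gamma$. Then for each compact $K\subset[0,\infty)\times\R$,
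\[
\iint_K|v^n-u|\,\d t\,\d x\to0\quad\text{in probability.}
\]
\end{theorem}

The \emph{blow-up set} $\cS$ consists of the points with no neighborhood on which $u$ is essentially bounded. We prove a partial regularity theorem in the spirit of \cite{CKN}, with a matching lower bound.

\begin{theorem}\label{thm:dim}
Let $\zeta:=\inf\{t:(t,x)\in\cS\text{ for some }x\}$. Almost surely:
\begin{itemize}
\item[(a)] $\cP^D(\cS\cap K)<\infty$ for every compact $K$;
\item[(b)] $\mu$ is carried by $\cS$ and vanishes on Borel sets of dimension less than $D$;
\item[(c)] $\dim\big(\cS\cap([0,t]\times\R)\big)=D$ for every $t>\zeta$.
\end{itemize}
If $u_0\not\equiv0$, then $\E\mu([0,t]\times\R)>0$, and hence $\P(\zeta\le t)>0$, for every $t>0$.
\end{theorem}

\begin{remark}\normalfont
By (a), the singular times form a set of ordinary Hausdorff dimension at most $D/2<1/2$. By (c), blow-up never consists of finitely many points. If $u_0$ is a positive constant, uniqueness makes $\{\zeta\le t\}$ invariant under spatial shifts of the noise, so $\zeta=0$ almost surely. In that case $u$ is singular in every initial time interval.
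\end{remark}

Here is the idea. The equation is invariant under
\begin{equation}\label{eq:scaling}
u\mapsto a(r)^{-1}u_{r^2t}(rx),\qquad a(r):=r^{-1/(2\gamma-2)}.
\end{equation}
A peak of width $r$ and height $a(r)$ has mass $r^D$. In the branching picture of \cite{MS,MuellerCritical}, such a peak breaks into narrower and higher ones. We show that it loses a fixed fraction of its expected mass within time $r^2$. Since the supply of mass is limited, a bounded region contains about $r^{-D}$ such peaks at most. Any excess of one solution over the smallest one must be produced in these few places. The excess is therefore concentrated enough to lose a fixed fraction of its own mass at every scale, and so it vanishes. The noise acts like an absorption term $-u^q$, and this last step is an analogue of the removable singularity theorems in \cite{BF,BP}.

The paper is arranged as follows. Section \ref{sec:loss} proves the estimate on loss of mass. Section \ref{sec:peaks} constructs bounded approximations and counts their peaks. Theorem \ref{thm:main} is proved in Section \ref{sec:main}, and the other two theorems in Section \ref{sec:rest}. Section \ref{sec:ext} lists possible extensions.

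We write $p_t$ and $P_t$ for the kernel and semigroup of $\partial_x^2$, and $\langle f,g\rangle:=\int fg\,\d x$. The symbol $\lesssim$ hides a constant that does not depend on the scale or on the approximation. For a random set $A$ we put $|A|_\varrho:=\E\iint_A\varrho\,\d t\,\d x$. Finally, $M:=\langle u_0,\varrho_0\rangle$.

\section{Loss of mass}\label{sec:loss}

We first collect some standard facts. Since $(\partial_t+\partial_x^2)\varrho\le-\frac34\varrho$, testing against cutoffs of $\varrho$ gives, for deterministic $f$ vanishing at negative times,
\begin{equation}\label{eq:zero}
f\ge0,\quad\iint\varrho f<\infty,\quad\sL f\le0\qquad\Longrightarrow\qquad f=0.
\end{equation}
A stochastic integral vanishes on the event where its quadratic variation does. Using countably many test functions, we see that almost surely the distribution $\varphi\dot W$ vanishes on every open set where $\varphi=0$. In the filtration of $W$ all martingales are continuous, and all adapted right-continuous processes are predictable.

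For a predictable field $\varphi$ and $h>0$, let
\[
V^h_\varphi(t,x):=\int_{(t-h)_+}^t\int_\R p_{t-s}(x-y)\varphi(s,y)\,W(\d s\,\d y),\qquad V_\varphi:=V_\varphi^\infty.
\]
Part (b) below is the version on the line of an estimate in \cite{Salins}.

\begin{lemma}\label{lem:conv}
(a) For $k\ge2$ and $h\le1$, we have $\E\iint\varrho|V_\varphi^h|^k\le C_kh^{k/4}\,\E\iint\varrho|\varphi|^k$.

(b) If $\E\iint\varrho|\varphi|^8<\infty$, then $V_\varphi$ is continuous. If $\E\iint|\varphi|^8<\infty$, then $V_\varphi\in C([0,T];C_0(\R))$ and $\E\sup_{[0,T]\times\R}|V_\varphi|^8\le C_T\,\E\iint|\varphi|^8$.
\end{lemma}

\begin{proof}
Part (a) follows from the inequalities of Burkholder and Jensen, because $\int_0^h\int p_s(y)^2e^{s+|y|}\,\d y\,\d s\lesssim h^{1/2}$.

For (b), the factorization formula \cite{DPZ} writes $V_\varphi$ as a multiple of the space-time convolution of $t^{-4/5}p_t$ with $Z$, where $Z$ is the stochastic convolution of $\varphi$ with $t^{-1/5}p_t$. On $[0,T]\times\R$ the first kernel is in $L^{8/7}$ and the second is in $L^2$. Hence $\E\|Z\|_{L^8}^8\lesssim\E\|\varphi\|_{L^8}^8$ as in (a), and H\"older's inequality gives the bound and the continuity. Both kernels remain in these spaces after multiplication by $e^{|x|}$, which gives the weighted statement.
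\end{proof}

We now come to the basic estimate. Local averages of the solution have superlinear quadratic variation, a fact which underlies moment blow-up results such as \cite{FLN}. A nonnegative local martingale with such quadratic variation is strict, and the associated backward equation has nonzero solutions with zero terminal value \cite{CH}. We use one of these solutions as a test function.

\begin{lemma}\label{lem:loss}
Let $w\ge0$ and $\varphi$ be predictable, with $\E w$ and $\E\varphi^2$ locally integrable. Suppose that
\[
\sL w=\varphi\dot W+\eta-\kappa,
\]
where $\eta,\kappa\ge0$ are adapted Radon measures, and that $|\varphi|\ge w^\gamma$ outside a predictable set $\cB$. For $L\ge2$ and $r>0$, put
\[
I:=[x_0-Lr,x_0+Lr],\qquad\phi(x):=\cos^4\Big(\frac{\pi(x-x_0)}{2Lr}\Big)\ind_I(x).
\]
Let $Y_t$ be the right-continuous version of $\langle w_t,\phi\rangle$. Then for all $\epsilon>0$ and $t\ge0$,
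\[
Y_t\le\epsilon r^D+\E\Big[C_1\,\kappa\big((t,t+r^2]\times I\big)+C_2\int_t^{t+r^2}Y_s^2\,\langle w_s\ind_\cB,\phi\rangle\,\d s\ \Big|\ \cF_t\Big].
\]
Here $C_1$ depends only on $\epsilon,L,\gamma$, and $C_2$ depends only on $\epsilon,L,\gamma,r$.
\end{lemma}

Note that $\phi\ge1/4$ on the middle half of $I$. The set $\cB$ will be empty except in the proof of Theorem \ref{thm:approx}.

\begin{proof}
By \eqref{eq:scaling} we may take $r=1$, and we shift time so that $t=0$. Since $\phi''\ge-3\phi$, the process $Z_s:=e^{3s}Y_s$ satisfies
\begin{equation}\label{eq:Z}
\d Z_s\ge\d N_s+e^{3s}\int\phi(x)\,(\eta-\kappa)(\d s\,\d x).
\end{equation}
Here $N$ is a continuous square integrable martingale with $\d\langle N\rangle_s=e^{6s}\langle\varphi_s^2,\phi^2\rangle\,\d s$. Call $s\le1$ \emph{good} if $\langle w_s\ind_\cB,\phi\rangle\le Y_s/2$. By H\"older's inequality, $\d\langle N\rangle_s\ge cZ_s^{2\gamma}\,\d s$ at good times, with $c=c(L,\gamma)>0$.

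Let $K:=2/(c\epsilon^{2\gamma-3})$ and $\hat y:=y-\epsilon$. For $s<1$ define
\[
G(s,y):=\hat y\exp\Big(-\frac K{(1-s)\hat y}\Big)\quad\text{if }y>\epsilon,
\]
and $G(s,y):=0$ otherwise. This function is smooth and convex in $y$. For $y>\epsilon$, direct computation gives
\[
0\le G_y\le1,\qquad G_s=-\hat y^3G_{yy}/K,\qquad|G_s|\le y^2/K.
\]
We also have $cy^{2\gamma}/2\ge\hat y^3/K$ there. So the term $G_s\,\d s+\frac12G_{yy}\,\d\langle N\rangle_s$ in It\^o's formula for $G(s,Z_s)$ is nonnegative at good times.

At other times this term vanishes unless $Z_s>\epsilon$, in which case $\langle w_s\ind_\cB,\phi\rangle\ge\epsilon e^{-3}/2$. It is therefore always at least $-CY_s^2\langle w_s\ind_\cB,\phi\rangle\,\d s$. The jump corrections are nonnegative by convexity.

The paths of $Z$ are bounded on $[0,1]$, so $G(s,Z_s)\to0$ as $s\uparrow1$. We obtain
\[
G(0,Y_0)\le-\int_0^1G_y\,\d N+e^3\kappa((0,1]\times I)+C\int_0^1Y_s^2\langle w_s\ind_\cB,\phi\rangle\,\d s.
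\]
Take conditional expectations, use $G(0,y)\ge e^{-K/\epsilon}(y-2\epsilon)$, and rename $2\epsilon$.
\end{proof}

\section{Bounded approximations and their peaks}\label{sec:peaks}

We use two facts from \cite{MuellerSupport,Shiga}. For a Lipschitz noise coefficient, solutions driven by the same noise preserve the order of their initial profiles. Also, the linear equation with noise term $gw\dot W$, where $g$ is bounded and predictable, is uniquely solvable and preserves nonnegativity.

Let $f$ be continuous with compact support, and $0\le f\le\ell$. The process \emph{cut at level $\ell$} starts from $f$ and follows \eqref{eq:she} until its maximum reaches $2\ell$. It is then replaced by its minimum with $\ell$, and the procedure is repeated. Only the Lipschitz coefficient $(y_+\wedge2\ell)^\gamma$ is involved.

The cutting times do not accumulate. Indeed, the expected mass is at most $\int f$, so Lemma \ref{lem:conv}(b) applies on bounded time intervals to the stochastic convolution $V$, stopped at the limit of these times. Consecutive cutting times $s<t$ satisfy $\|V_t-P_{t-s}V_s\|_\infty\ge\ell$, and $V$ is uniformly continuous.

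Applying the comparison principle between cuts gives the following.
\begin{equation}\label{eq:order}
\begin{gathered}
\text{A process cut at level $\ell$ which starts below}\\
\text{a process cut at level $\ell'\ge2\ell$ stays below it.}
\end{gathered}
\end{equation}

Fix $\chi\in C_c(\R)$ which is even, nonincreasing on $\R_+$ and equal to $1$ near zero. For $n\ge\|u_0\|_\infty$ a power of two, let $u^n$ be cut at level $n$ and start from $u_0^n:=u_0\chi(\cdot/n)$. By \eqref{eq:order} the sequence increases, and we define
\[
u:=\sup_nu^n.
\]
Each $u^n\wedge n$ is continuous, so the supremum and essential supremum of $u$ agree on open sets. Moreover,
\begin{equation}\label{eq:un}
\sL u^n=\delta_0\otimes u_0^n+(u^n)^\gamma\dot W-\kappa^n,
\end{equation}
where the measure $\kappa^n\ge0$ records the cuts and is carried by $\{u^n\ge n\}$. Taking expectations shows that $\E u^n_t\le P_tu_0$, and that
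\begin{equation}\label{eq:mass}
\E\langle u_t^n,\varrho_t\rangle\le e^{-3t/4}M,\qquad\E\int\varrho\,\d\kappa^n\le M,\qquad\E\kappa^n(Q_0)\lesssim\|u_0\|_\infty
\end{equation}
uniformly over unit squares $Q_0$.

The next lemma passes from averages to point values.

\begin{lemma}\label{lem:improve}
Let $2\gamma<s<10\gamma$. There is $\delta=\delta(s,\gamma)\in(0,1)$ with the following property. For a stopping time $\tau$, put $m(a):=|\{t<\tau,\ u^n>a\}|_\varrho$ and $b:=\sup_{a>0}a^sm(a)$. Then $b<\infty$, and for $a=a(r)\ge1$ and $h=\delta r^2$,
\[
m(a)\le\big|\{t<\tau,\ P_{h\wedge t}u^n_{(t-h)_+}>a/3\}\big|_\varrho+\tfrac12ba^{-s}.
\]
\end{lemma}

\begin{proof}
The number $b$ is finite because $u^n$ is bounded. Split $(u^n)^\gamma\ind_{\{t<\tau\}}=\varphi_1+\varphi_2$ according to whether $u^n>a$ or $u^n\le a$. Since $\kappa^n\ge0$, the mild form of \eqref{eq:un} gives, for $t<\tau$,
\[
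u_t^n\le P_{h\wedge t}u^n_{(t-h)_+}+V^h_{\varphi_1}+V^h_{\varphi_2}.
\]
The range of $s$ ensures that $\E\iint\varrho\varphi_1^2\lesssim ba^{2\gamma-s}$ and $\E\iint\varrho\varphi_2^{10}\lesssim ba^{10\gamma-s}$. Now use Lemma \ref{lem:conv}(a) with $k=2$ and $k=10$, and recall that $ra^{2\gamma-2}=1$. Chebyshev's inequality gives
\[
|\{V^h_{\varphi_1}>a/3\}|_\varrho+|\{V^h_{\varphi_2}>a/3\}|_\varrho\lesssim(\delta^{1/2}+\delta^{5/2})\,ba^{-s}.
\]
It remains to take $\delta$ small.
\end{proof}

\begin{proposition}\label{prop:weak}
There is $C=C(\gamma)$ such that $|\{u>a\}|_\varrho\le CMa^{-q}$ for all $a>0$.
\end{proposition}

\begin{proof}
It suffices to treat $u^n$. For $a\le1$ the claim follows from \eqref{eq:mass}. Let $a=a(r)\ge1$, so that $r^2/a=a^{-q}$. We apply Lemma \ref{lem:improve} with $s=q$ and $\tau=\infty$, and estimate its first term. By \eqref{eq:mass}, the times $t\le h$ contribute at most $3hM/a\le3Ma^{-q}$.

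For the other times, take $\phi$ from Lemma \ref{lem:loss} with $L=2$ and $x_0=0$, and set $\bar u_t:=r^{-1}\phi*u_t^n$. Apply that lemma at each point $(t,x)$ and integrate against $\varrho$. This gives
\[
\E\iint\varrho\,(\bar u-\epsilon a)_+\le C_\epsilon r^2\,\E\int\varrho\,\d\kappa^n\le C_\epsilon r^2M.
\]
Since $p_h\le c_1r^{-1}p_{r^2}*\phi$ with $c_1=c_1(\delta)$, we have
\[
P_hu^n_t\le c_1\epsilon a+c_1P_{r^2}(\bar u_t-\epsilon a)_+.
\]
Take $\epsilon=1/(6c_1)$. By Markov's inequality, the times $t>h$ contribute at most $CMr^2/a$. Altogether $b\le CM+b/2$, which proves the claim.
\end{proof}

As $2\gamma<q<8\gamma$, the proposition yields $\E\iint\varrho u^{2\gamma}\le C(\gamma)(1+M)$ and
\begin{equation}\label{eq:sum}
r^{-3}\,\E\iint\varrho\,\Theta\big(u/a(r)\big)\lesssim r^{-D},\qquad\Theta(y):=y^{2\gamma}\wedge y^{8\gamma}.
\end{equation}

For $r=2^{-j}$ we tile $[0,\infty)\times\R$ by boxes $Q=[t_Q,t_Q+r^2)\times[x_Q,x_Q+r)$, which we call boxes of size $r$. Put $\varrho_Q:=\varrho_{t_Q}(x_Q)$ and
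\[
Q^*:=[(t_Q-2r^2)_+,\,t_Q+4r^2]\times[x_Q-4r,\,x_Q+5r].
\]
Fix $r_0\le1$ with $a(r_0)\ge\|u_0\|_\infty$.

\begin{proposition}\label{prop:count}
There is a universal constant $H$ with the following property. Call a box $Q$ of size $r\le r_0$ \emph{bad} if $\sup_Qu>(H+1)a(r)$. Then, summing over boxes of size $r$,
\[
\sum_Q\varrho_Q\,\P(Q\text{ is bad})\lesssim r^{-D},\qquad\sum_Q\varrho_Q\,\P(Q\cap\cS\ne\emptyset)\lesssim r^{-D}.
\]
\end{proposition}

\begin{proof}
A box which meets $\cS$ is bad or touches a bad box, so it is enough to prove the first bound. Rescale and translate so that $Q=[0,1)^2$, and let $v$ be the rescaled $u^n$. Suppose first that $t_Q\ge2r^2$, so that $Q^*$ becomes $[-2,4]\times[-4,5]$. Put
\[
Q':=[-1,1]\times[-1,2],\qquad Q'':=[2,3]\times[0,1].
\]

We start with a Beurling-type estimate. Let $\Gamma$ be a path in $Q'$ from $Q$ to the bottom or the sides of $Q'$. It crosses $[-1,0]\times[-1,2]$ in the time direction, or it crosses one of $[-1,1]\times[-1,0]$ and $[-1,1]\times[1,2]$ in the space direction. Run a space-time Brownian motion backwards in time from a point of $Q''$. It crosses any given one of these three rectangles in the other direction, before leaving $Q^*$, with probability at least some universal $\theta>0$. It then meets $\Gamma$.

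Set $H:=3/\theta$, and take $n>(H+2)a(r)$. Let $z$ be the stochastic convolution of $v^\gamma\ind_{\{v<H+2\}}\ind_{Q^*}$, and put
\[
y:=v\wedge(H+2)-z.
\]
This function is continuous. By \eqref{eq:un}, it solves the heat equation inside $Q^*$ wherever $v<H+2$. We claim that
\begin{equation}\label{eq:claim}
\sup_{Q^*}|z|\le1\quad\text{and}\quad\sup_Qv>H+1\qquad\Longrightarrow\qquad v\ge1\text{ on }Q''.
\end{equation}

Under these hypotheses $y\ge-1$, and $y$ solves the heat equation wherever $y<H+1$. Also, some component $U$ of $\{y>H\}\cap Q'$ meets $Q$. Suppose $U$ misses the bottom and the sides of $Q'$, and let $t_1$ be the infimum of its times. We have $y=H$ on $\bar U\setminus U$, and this set includes all points of $\bar U$ at time $t_1$. So $y<H+1$ on $\bar U\cap\{t\le t_2\}$ for some $t_2>t_1$. The maximum principle then gives $y\le H$ on that set, a contradiction.

Thus $\{y>H\}$ contains a path $\Gamma$ as above. Stop the Brownian motion when it meets $\{y\ge H\}$ or leaves $Q^*$. Optional stopping gives $y\ge\theta H-1=2$ on $Q''$, which proves \eqref{eq:claim}.

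If $t_Q<2r^2$, discard from all rectangles the part before the initial time. At the initial time $y\le1<H$, so $U$ cannot reach it, and the same argument applies.

By \eqref{eq:claim} and Lemma \ref{lem:conv}(b),
\[
\P\Big(\sup_Qv>H+1\Big)\lesssim\E\iint_{Q^*}(v\wedge1)^{8\gamma}.
\]
Let $n\to\infty$, undo the scaling, and sum over $Q$ using \eqref{eq:sum}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

We first check that $u$ is a solution, then that it is the smallest one, and finally that there is no larger one.

\begin{proposition}\label{prop:exist}
There is a measure $\mu$ carried by $\cS$ such that $(u,\mu)$ is a solution. Almost surely, $\cP^D(\cS\cap K)<\infty$ for all compact $K$.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:weak} and dominated convergence, $\E\iint\varrho\,|u^\gamma-(u^n)^\gamma|^2\to0$. Hence \eqref{eq:un} shows that $\int\phi\,\d\kappa^n$ converges in $L^2(\P)$ for every test function $\phi$. Along a subsequence, $\kappa^n$ therefore converges vaguely almost surely to a Radon measure $\mu\ge0$, and Definition \ref{def}(i) holds. This measure is adapted to $W$, so it is predictable.

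If $u$ is bounded on an open set, then $\kappa^n$ vanishes there for large $n$. So $\mu$ is carried by the closed set $\cS$. Proposition \ref{prop:count} and Fatou's lemma show that $\cP^D(\cS\cap K)<\infty$. As $D<1$, we may take $E=\cS$ in (ii).
\end{proof}

\begin{proposition}\label{prop:min}
If $(v,\mu')$ is a solution with initial profile $v_0\ge u_0$, then $v\ge u$ almost everywhere.
\end{proposition}

\begin{proof}
Fix $n$. Put $w:=u^n-v$ and $g:=((u^n)^\gamma-v^\gamma)/w$, with $g=0$ where $w=0$. Let $E$ be the exceptional set of $v$. We first show that almost surely
\begin{equation}\label{eq:kato}
\sL w_+\le gw_+\dot W\quad\text{on }\R^2\setminus E.
\end{equation}
The argument is a local form of the comparison proof in \cite{DP}.

Fix an integer $k$, a closed rectangle $B$, and a smooth $\xi\ge0$ supported in $B$ which equals $1$ on a smaller open rectangle $B'$. Let $\tau$ be the infimum of the times $t$ such that $B\cap\{s\le t\}$ is charged by $\mu'+\ind_{\{v>k\}}\d s\,\d x$, or the $k$th cutting time if that is earlier. Before $\tau$, the field $\tilde w:=\xi w$ solves
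\[
\sL\tilde w=\tilde g\tilde w\dot W+F-J,
\]
where
\[
\tilde g:=g\ind_B,\qquad F:=w(\xi_t+\xi_{xx})-2(w\xi_x)_x,\qquad J:=\xi\big(\kappa^n+\delta_0\otimes(v_0-u_0^n)\big).
\]
Here $\tilde g$ is bounded, $F$ is bounded in $H^{-1}(\R)$ and vanishes on $B'$, and $J$ consists of at most $k$ bounded nonnegative jumps. Set all three to zero from time $\tau$ on, and continue $\tilde w$ accordingly.

Let $W^N$ be the projection of $W$ on the first $N$ elements of an orthonormal basis of $L^2(\R)$ consisting of bounded functions. Let $w^N$ solve the same linear equation with $W^N$ in place of $W$. The mild formulation and Gronwall's lemma with kernel $(t-s)^{-1/2}$ give $w^N\to\tilde w$ in $L^2(\Omega\times[0,T]\times\R)$.

Between jumps, $w^N$ is a variational solution in $L^2_tH^1_x$. So It\^o's formula \cite{Pardoux} applies to $\langle\psi(w^N_t),\phi_t\rangle$, where $0\le\phi\in C_c^\infty(B')$. We take $\psi\in C^2$ with $\psi=0$ on $\R_-$, $\psi'=1$ on $[\epsilon,\infty)$ and $0\le\psi''\le2/\epsilon$. The term $F$ does not contribute. The jumps and the term $-\psi''(w^N)|w^N_x|^2$ are nonpositive. The It\^o correction is $O(\epsilon)$ for fixed $N$, because $y^2\psi''(y)\le2\epsilon$.

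Letting $\epsilon\to0$ and then $N\to\infty$ gives $\sL\tilde w_+\le\tilde g\tilde w_+\dot W$ on $B'$. If $B$ misses $E$, then $\tau$ is later than all of $B$ for large $k$. Countably many choices of $B,B',k$ now give \eqref{eq:kato}.

We next remove $E$, by a deterministic argument. Both $w_+$ and $gw_+=((u^n)^\gamma-v^\gamma)_+$ are bounded. Hence $y:=w_+-V_{gw_+}$ is locally bounded, and $\sL y\le0$ off $E$. Let $0\le\phi\in C_c^\infty(\R^2)$. After subtracting a constant, we may assume $y\le0$ on the support of $\phi$.

Cover the part of $E$ in that support by finitely many open parabolic balls with radii satisfying $\sum r_i<\epsilon$. Let $f$ be a sum of smooth bumps, one for each ball and equal to $1$ on it. Then
\[
\|f\|_{L^1}+\|f_x\|_{L^1}+\|f_t+f_{xx}\|_{L^1}\lesssim\epsilon.
\]
The function $\omega:=(1-f)_+^3$ vanishes on the balls, and $\omega_t+\omega_{xx}\ge-3|f_t+f_{xx}|$ by convexity. Since $y\le0$,
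\[
0\le\iint y\,(\partial_t+\partial_x^2)(\phi\omega)\le\iint y\,(\partial_t+\partial_x^2)\phi+O(\epsilon).
\]
Thus \eqref{eq:kato} holds on all of $\R^2$. Take expectations and apply \eqref{eq:zero} to get $\E w_+=0$. Finally let $n\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Only uniqueness remains. Let $(v,\mu')$ be a solution starting from $u_0$. By Proposition \ref{prop:min}, $w:=v-u\ge0$. It satisfies
\[
\sL w=\varphi\dot W+\mu-\mu',\qquad\varphi:=v^\gamma-u^\gamma\ge w^\gamma.
\]

We begin by decomposing $\mu-\mu'$ in a predictable way. By Definition \ref{def}(i), $\lambda:=\mu+\mu'$ has locally finite mean. The Radon--Nikodym theorem gives a predictable field $\vartheta\in[0,1]$ with $\E\int\Phi\,\d\mu=\E\int\Phi\vartheta\,\d\lambda$ for all predictable $\Phi\ge0$. For bounded $A$, the process $(\mu-\vartheta\lambda)([0,t]\times A)$ is then a predictable martingale of finite variation starting at zero. So it vanishes, and $\mu=\vartheta\lambda$. Hence
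\[
\mu-\mu'=\eta-\kappa,\qquad\eta:=(2\vartheta-1)_+\lambda,\qquad\kappa:=(2\vartheta-1)_-\lambda.
\]
Note that $\eta\le\mu$, so $\eta$ is carried by the blow-up set $\cS$ of $u$. We will show that $\eta=0$.

Let $Q$ be a box of size $r\le r_0$, and put $T:=t_Q+r^2$. Define $Y$ as in Lemma \ref{lem:loss}, with $L=2$ and $x_0=x_Q$. Let $\tau$ be the first time that $\eta$ charges $Q$, with $\tau:=T$ if $\eta(Q)=0$. Integrate the rescaled form of \eqref{eq:Z} over $[\tau,T]$ and use $Y_{\tau-}\ge0$. This gives
\[
\tfrac14\eta(Q)\le e^3\big(Y_T\ind_{\{\eta(Q)>0\}}+\kappa(Q^*)\big)-(N_T-N_\tau).
\]
We bound $Y_T$ by Lemma \ref{lem:loss}, and obtain
\[
\E[\eta(Q)\mid\cF_{t_Q}]\le4e^3\epsilon r^D\,\P(Q\cap\cS\ne\emptyset\mid\cF_{t_Q})+C_\epsilon\,\E[\kappa(Q^*)\mid\cF_{t_Q}].
\]

Let $\xi\ge0$ be deterministic and continuous with compact support. Let $\Phi$ be a continuous adapted field with values in $[0,1]$. Multiply the last inequality by $(\xi\Phi)(t_Q,x_Q)$, take expectations, sum over $Q$, and let $r\to0$. The sets $Q^*$ have bounded overlap, so Proposition \ref{prop:count} yields
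\[
\E\int\xi\Phi\,\d\eta\le C_\xi\,\epsilon+C_\epsilon'\,\E\int\xi\Phi\,\d\kappa.
\]
The constants do not depend on $\Phi$. Continuous adapted fields generate the predictable $\sigma$-field, so by approximation in $L^1$ the bound holds for every predictable $\Phi$ with values in $[0,1]$.

Choose $\Phi=\ind_{\{\vartheta>1/2\}}$. The last term vanishes, and we get $\E\int\xi\,\d\eta\le C_\xi\epsilon$ for every $\epsilon>0$. Thus $\eta=0$. Now $\sL\,\E w\le0$, and \eqref{eq:zero} gives $w=0$. It follows that $\mu'=\mu$ as well.
\end{proof}

\section{Proofs of Theorems \ref{thm:approx} and \ref{thm:dim}}\label{sec:rest}

The fields $v^n$ conserve expected mass, so Lemma \ref{lem:loss} is of no use for them as they stand. We will stop them when their mass becomes large. This is a rare event, but it removes enough mass in expectation.

\begin{proof}[Proof of Theorem \ref{thm:approx}]
Fix $R>M$, and let $\tau=\tau_n$ be the first time that the continuous supermartingale $\langle v_t^n,\varrho_t\rangle$ reaches $R$. Then $\P(\tau<\infty)\le M/R$. It\^o's formula for $(R-\langle v^n_t,\varrho_t\rangle)^2$ gives $\E\int_0^\tau\int\varrho^2\sigma_n(v^n)^2\le R^2$. By the mild formulation, $v^n\ind_{\{t<\tau\}}$ is therefore bounded in $L^2(\Omega\times K)$ for compact $K$. In particular,
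\begin{equation}\label{eq:top}
\E\iint_Kv^n\ind_{\{v^n>n,\ t<\tau\}}\to0.
\end{equation}

Let $k$ be the largest power of two with $2k\le n$, and set $w:=v^n-u^k$. Then
\[
\sL w=gw\dot W+\delta_0\otimes(u_0-u_0^k)+\kappa^k,
\]
where $g$ is a difference quotient of $\sigma_n$, and so is bounded. For a box $Q$, let $w^Q$ solve this linear equation with $\ind_Q\kappa^k$ as its only source. Then $0\le w^Q\le w$, and $w^Q$ is additive in $Q$. On $\{v^n\le n\}$ we have $g\ge w^{\gamma-1}$, so that $gw^Q\ge(w^Q)^\gamma$.

Thus Lemma \ref{lem:loss} applies to $w^Q\ind_{\{t<\tau\}}$, with $\cB=\{v^n>n\}$ and killing measure $\kappa^Q:=\delta_\tau\otimes w_\tau^Q$. Define
\[
X^Q(t):=\E\big[\langle w_t^Q,\varrho_t\rangle;\ t<\tau\big]\le\E\int_Q\varrho\,\d\kappa^k.
\]
If $Q$ has size $r$, there is no source after time $t_Q+r^2$. Hence
\begin{equation}\label{eq:decrease}
X^Q(s)-X^Q(t)\ge\E\int_{(s,t]\times\R}\varrho\,\d\kappa^Q\ge0,\qquad t_Q+r^2\le s\le t.
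\end{equation}

Fix a unit box $Q_0$. For $r=2^{-j}\le r_0$, put
\[
F_j:=\limsup_{n\to\infty}\sum_{Q\subset Q_0}X^Q(t_Q+3r^2),
\]
where the sum runs over boxes of size $r$. By \eqref{eq:mass}, $\sup_jF_j<\infty$. We claim that $F_j=0$.

Let $\epsilon>0$ and $s:=t_Q+2r^2$. The mean of $w^Q$ solves the heat equation with source $\E[\ind_Q\kappa^k]$. So there is $L=L(\epsilon)$ for which
\[
\E\int_{|x-x_Q|>Lr/2}w^Q_s(x)\,\d x\le\epsilon\,\E\kappa^k(Q).
\]
We estimate the remaining mass by Lemma \ref{lem:loss}. For large $n$, $w^Q$ vanishes unless $Q$ is bad. Before $\tau$, the process $Y$ is bounded on bounded time intervals, uniformly in $n$. The term containing $\cB$ therefore tends to zero by \eqref{eq:top}. Using \eqref{eq:decrease}, we arrive at
\[
X^Q(s)\le\epsilon e_Q+A\big(X^Q(s)-X^Q(s+r^2)\big)+o(1),
\]
where $e_Q:=4r^D\P(Q\text{ is bad})+\E\kappa^k(Q)$, and $A\ge1$ depends only on $\epsilon$, $\gamma$ and $Q_0$.

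By Proposition \ref{prop:count} and \eqref{eq:mass}, $\sum_{Q\subset Q_0}e_Q\le c_1$, with $c_1$ independent of $j$, $n$ and $\epsilon$. Each box $Q'\subset Q$ of size $r/2$ satisfies $t_{Q'}+3(r/2)^2\le s$. So \eqref{eq:decrease} gives $\limsup_n\sum_QX^Q(s)\le F_{j+1}$. Therefore
\[
F_j\le(1-A^{-1})F_{j+1}+A^{-1}c_1\epsilon.
\]
Iteration gives $F_j\le c_1\epsilon$, and the claim follows.

For any $T$, the claim and \eqref{eq:decrease} imply $\limsup_n\int_0^TX^{Q_0}(t)\,\d t\lesssim r^2$. Since $r$ is arbitrary, this limit is zero. We may sum over $Q_0$ by dominated convergence, because $X^{Q_0}\lesssim\varrho_{Q_0}$. The initial source contributes at most $T\langle u_0-u_0^k,\varrho_0\rangle$, which tends to zero. Hence
\[
\E\int_0^{T\wedge\tau}\langle v_t^n-u_t^k,\varrho_t\rangle\,\d t\to0.
\]
Since $u^k\uparrow u$ and $R$ is arbitrary, the theorem follows.
\end{proof}

We turn to the lower bound on the dimension, which takes two lemmas.

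\begin{lemma}\label{lem:frostman}
Almost surely, every Borel set of positive $\mu$-measure has dimension at least $D$.
\end{lemma}

\begin{proof}
Let $Q$ have size $r\le r_0$, and rescale it to unit size. The rescaled initial profile is at most $1$. Test the equation against a smooth $\phi\ge\ind_Q$ which vanishes outside $Q^*$ at nonnegative times. This gives
\[
\mu(Q)\lesssim1+\iint_{Q^*}u\ind_{\{u>1\}}+|N_1|+|N_2|,
\]
where $N_1$ and $N_2$ are the integrals of $\phi u^\gamma\,\d W$ over $\{u>1\}$ and $\{u\le1\}$. We have $\mu(Q)=0$ unless $Q$ meets $\cS$, and $N_2^2\le1+N_2^8$. Burkholder's inequality therefore gives
\[
\E\mu(Q)^2\lesssim\P(Q\cap\cS\ne\emptyset)+\E\iint_{Q^*}\Theta(u).
\]
Undo the scaling and sum over $Q$. By \eqref{eq:sum} and Proposition \ref{prop:count},
\[
\sum_Q\varrho_Q\,\E\mu(Q)^2\lesssim r^{2D}r^{-D}=r^D.
\]

Let $Q_j(z)$ be the box of size $2^{-j}$ containing $z$. By the last bound, the set where $\mu(Q_j(z))>j^22^{-jD}$ has expected $\varrho\mu$-measure $O(j^{-2})$. So almost surely, $\mu$-almost every $z$ satisfies $\mu(Q_j(z))\le j^22^{-jD}$ for all large $j$. The mass distribution principle finishes the proof.
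\end{proof}

Lemma \ref{lem:loss}, applied to $u$ at time zero, gives
\begin{equation}\label{eq:positive}
\langle u_0,\phi\rangle\le\epsilon r^D+(1+C_1)\,\E\mu([0,r^2]\times I).
\end{equation}
From now on $(\cF_t)$ is the filtration of $W$. Define the stopping time
\[
\zeta':=\inf\big\{t:\dim\big(\cS\cap([0,t]\times\R)\big)\ge D\big\}.
\]

\begin{lemma}\label{lem:trigger}
For each $\epsilon\in(0,1)$ there is $c>0$ with the following property. Let $T$ be a stopping time and $J$ an $\cF_T$-measurable dyadic interval. Suppose that, for some $n$, we have $\int_Ju_T^n\ge\epsilon|J|^D$ on $\{T<\infty\}$. Then $\P(\zeta'\le T+|J|^2\mid\cF_T)\ge c$ on that event.
\end{lemma}

\begin{proof}
Choose an $\cF_T$-measurable continuous $f$, supported in $J$, with $0\le f\le u_T^n$ and $\int f=\frac12\epsilon|J|^D$. Carry out the construction of Section \ref{sec:peaks} from $f$, using the noise after time $T$. By \eqref{eq:order}, the result lies below $u_{T+\cdot}$, so its blow-up set is contained in the shift of $\cS$.

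Again by \eqref{eq:order}, the construction does not depend on the sequence of cutting levels, so it commutes with \eqref{eq:scaling}. It is therefore enough to treat $T=0$, $J=[0,1]$ and $u_0=f$.

Let $K:=[0,1]\times[-2,2]$. Use \eqref{eq:positive} with $L=2$, $r=1$, $x_0=0$ and with $\epsilon/16$ in place of $\epsilon$. This gives $\E\mu(K)\ge c_1(\epsilon)>0$. Since $M\le1$, Definition \ref{def}(i) and Proposition \ref{prop:weak} give $\E\mu(K)^2\le c_2$, uniformly in $f$. Thus $\P(\mu(K)>0)\ge c_1^2/c_2$. On this event $\zeta'\le1$, by Lemma \ref{lem:frostman}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dim}]
Parts (a) and (b) follow from Proposition \ref{prop:exist} and Lemma \ref{lem:frostman}. The final assertion follows from \eqref{eq:positive} with $\epsilon$ small. For (c) we must show that $\zeta'\le\zeta$.

Let $\delta$ be given by Lemma \ref{lem:improve} for $s=9\gamma$, and let $\epsilon>0$ be small. Let $T_{j,n}$ be the first time that $\int_Ju_t^n\ge\epsilon|J|^D$ for some dyadic interval $J\subset[-n,n]$ with $1/n\le|J|\le2^{-j}$. These times decrease in $n$ to a limit $T_j$, and the $T_j$ increase to a limit $T_\infty$. We prove that $\zeta'\le T_\infty\le\zeta$.

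For $t<T_j$ and $r\le2^{-j}$, summing over dyadic intervals of length comparable to $r$ gives $P_{\delta r^2}u^n_t\le C_\delta\,\epsilon\,a(r)$. Fix $\epsilon$ so that $C_\delta\epsilon\le1/3$. With $\tau=T_j$, the first term in Lemma \ref{lem:improve} then vanishes once $a\ge a(2^{-j})\vee3\|u_0\|_\infty$. So $b$ is bounded uniformly in $n$, and
\[
\E\int_0^{T_j}\int\varrho\,u^{8\gamma}<\infty.
\]
Before $T_j$ we have $u\le\|u_0\|_\infty+V_\varphi$ almost everywhere, with $\varphi:=u^\gamma\ind_{\{t<T_j\}}$. By Lemma \ref{lem:conv}(b), $V_\varphi$ is continuous. Hence $T_j\le\zeta$ for every $j$.

Next apply Lemma \ref{lem:trigger} at $T_{j,n}$ and let $n\to\infty$. For every $A\in\cF_{T_j}$ contained in $\{T_j<\infty\}$, we get
\[
\P\big(A\cap\{\zeta'\le T_\infty+4^{-j}\}\big)\ge c\,\P(A).
\]
Let $G:=\{T_\infty<\zeta'\}$, which belongs to $\cF_{T_\infty}$. Since martingales are continuous, $\P(G\mid\cF_{T_j})\to\ind_G$ almost surely. Take $A=\{T_j<\infty,\ \P(G\mid\cF_{T_j})>1/2\}$ and let $j\to\infty$. The left side tends to zero, and the right side tends to $c\,\P(G)$. So $\P(G)=0$, which means that $\zeta'\le T_\infty$ almost surely.
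\end{proof}

\section{Possible extensions}\label{sec:ext}

We close with questions that are not settled here.
\begin{itemize}
\item Do the theorems hold for the fractional Laplacian and the Riesz noise of \cite{FJL}? Scaling suggests the dimension $d-(\alpha-\beta)/(2\gamma-2)$. The crossing argument in Proposition \ref{prop:count} needs $d=1$ and $\alpha=2$.
\item The proof of Theorem \ref{thm:approx} suggests that the interacting diffusions of \cite{FJL,JKM} also converge to $u$ after blow-up. This would require a lattice approximation theorem for the cut processes.
\item Can Definition \ref{def}(ii) be weakened to ask only that $\mu$ be carried by the blow-up set, with no assumption on the size of that set?
\end{itemize}

\end{document}
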